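\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\mc}{\mathcal}\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\Li}{\operatorname{Li}}\newcommand{\CT}{\operatorname{CT}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\dist}{\operatorname{dist}}
\allowdisplaybreaks

\title{A Hardy--Ramanujan theorem for all $q$-hypergeometric series}
\author{Claude}
\date{Autonomous unpublished manuscript}

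\begin{document}

\begin{abstract}
How can the coefficients of a $q$-hypergeometric series grow? We answer this for convergent multiple sums of any rank, over any rational polyhedron and with arbitrary cancellation. There are two possibilities. Either the coefficients are bounded by a polynomial, or they have an expansion of Hardy--Ramanujan type in terms $\zeta^{-n}e^{2\sqrt{Vn}}$, where $\zeta$ is a root of unity and $V$ is built from dilogarithms of algebraic numbers. No intermediate growth occurs. This gives a common framework for biases in partitions and for the sign patterns observed by Andrews. We assume neither modularity, nor positivity, nor nondegeneracy of saddle points.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Hardy and Ramanujan \cite{HR} used modularity to expand the partition function in exponentials $e^{c\sqrt n}$ attached to roots of unity. Most generating functions in partition theory are $q$-hypergeometric but not modular, and their coefficients have been studied one family at a time. Bringmann, Man, Rolen, and Storzer \cite{BMRS} found asymptotics for the parity bias of Kim, Kim, and Lovejoy \cite{KKL} in partitions into distinct parts. To do so they extended the analysis of Nahm sums in \cite{GZ,VZ} to a sum over a cone. Arguments of this kind expand around the largest summand, so they do not see anything exponentially smaller than the sum of the absolute values.

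When the summands cancel, similar series can behave very differently. With $(x;q)_n:=\prod_{j=0}^{n-1}(1-xq^j)$, Andrews \cite{An} singled out
\[
\sigma(q):=\sum_{n\ge0}\frac{q^{n(n+1)/2}}{(-q;q)_n},\qquad v_1(q):=\sum_{n\ge0}\frac{q^{n(n+1)/2}}{(-q^2;q^2)_n}.
\]
The coefficients of $\sigma$ are $O(n^\e)$ \cite{ADH}. Folsom, Males, Rolen, and Storzer \cite{FMRS} showed that those of $v_1$ oscillate with an amplitude of the type $e^{c\sqrt n}$, where $c$ comes from the dilogarithm of $e^{\pi i/3}$. Recently Kalita, Kundu, Storzer, and Wang \cite{KKSW} treated further families of single sums and suggested that a general theory lies behind them. In this paper we determine the possible asymptotic behavior of all such series.

By a \emph{$q$-hypergeometric series} we mean a finite $\C$-linear combination of sums
\begin{equation}\label{eq:def}
\sum_{n\in\mc P\cap\Z^r}\chi(n)\,q^{Q(n)}\prod_{j}\big(\xi_jq^{a_j};\xi_j'q^{b_j}\big)_{L_j(n)}^{\pm1}.
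\end{equation}
Here $\mc P\subseteq\R^r$ is a rational polyhedron and $\chi$ is a periodic function times a polynomial. The polynomial $Q\in\Q[n]$ has degree at most two and tends to $+\infty$ on $\mc P\cap\Z^r$. In the finite product, $\xi_j,\xi_j'$ are roots of unity, $a_j,b_j\in\Q_{>0}$, and $L_j$ is either $\infty$ or an integral affine function which is nonnegative on $\mc P$.

This class is a ring. It contains Nahm sums, eta quotients, Ramanujan's mock theta functions, and false theta functions. It also contains the generating function of partitions, or of partitions into distinct parts, subject to any rational linear inequalities between the numbers of parts in given residue classes.

Let $\mc L\subset\C$ be the $\Q$-span of all values of $\Li_2(\alpha)$ and $\log(\alpha)\log(\beta)$ with $\alpha,\beta$ nonzero and algebraic. A \emph{power-log expansion} as $x\to\infty$ is an asymptotic expansion consisting of finitely many series $x^\alpha\log(x)^l\sum_{k\ge0}c_kx^{-k}$ with $\alpha\in\C$ and $l\in\N_0$.

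\begin{thm}\label{thm:main}
Let $\sum_na(n)q^n$ be a $q$-hypergeometric series in integral powers of $q$, and let $\e>0$. There are finitely many distinct pairs $(\zeta_j,V_j)$, with $\zeta_j$ a root of unity and $V_j\in\mc L\setminus(-\infty,0]$, such that
\[
a(n)=\sum_j\zeta_j^{-n}e^{2\sqrt{V_jn}}\,S_j\big(\sqrt n\big)+O\big(e^{\e\sqrt n}\big)
\]
as $n\to\infty$. Here $\re\sqrt{V_j}>0$, and each $S_j$ has a nonzero power-log expansion.
\end{thm}

The sum may be empty for every $\e$. Our second theorem shows that the coefficients are then far smaller than the error term suggests.

\begin{thm}\label{thm:gap}
If the coefficients of a $q$-hypergeometric series satisfy $a(n)=O(e^{\e\sqrt n})$ for every $\e>0$, then $a(n)=O(n^C)$ for some $C$.
\end{thm}

Thus growth like $n^{\log n}$, $e^{n^{1/3}}$, or $e^{\sqrt{n/\log n}}$ is impossible. If two partition functions with $q$-hypergeometric generating functions differ by at most $e^{o(\sqrt n)}$, then they differ by at most a polynomial. Together the theorems give a dichotomy, and with it an unconditional analogue for partitions of the densities that Rubinstein and Sarnak \cite{RS} attach to prime races.

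\begin{cor}\label{cor:main}
Let $a(n)$ be as in Theorem \ref{thm:main}. Either $a(n)=O(n^C)$ for some $C$, or
\begin{equation}\label{eq:lead}
a(n)=e^{c\sqrt n}n^\alpha\log(n)^l\Bigg(\sum_{j=1}^J\kappa_j\zeta_j^{-n}e^{i\gamma_j\sqrt n}n^{i\beta_j}+o(1)\Bigg).
\end{equation}
Here $c>0$, $\alpha,\beta_j,\gamma_j\in\R$, $l\in\N_0$, $J\ge1$, $\kappa_j\ne0$, the triples $(\zeta_j,\gamma_j,\beta_j)$ are distinct, and $(c+i\gamma_j)^2\in\mc L$.

Suppose that \eqref{eq:lead} holds, that $a(n)$ is real, and that $\zeta_j^N=1$ for all $j$. Consider a residue class modulo $N$ on which the sum over $j$ is not identically zero; there is at least one. Within this class, the sets $\{n:a(n)>0\}$ and $\{n:a(n)<0\}$ have logarithmic densities, and these add up to $1$.
\end{cor}

\begin{rmk}
These results describe the form of the answer. We give no algorithm that finds the terms for a given series. We also do not prove that the powers of $n$ are rational, which is why the $\beta_j$ appear in \eqref{eq:lead}.
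\end{rmk}

The proofs have two independent inputs. The first is a transformation law under $\tau\mapsto-1/\tau$, where $q=e^{2\pi i\tau}$, whose coefficients continue across the real axis. Laws of this type are the holomorphic quantum modularity of Garoufalidis and Zagier \cite{GZ2}. Their derivation from the state integrals of \cite{AK} goes back to \cite{GK,GW,Wh}, where various families are treated. We need the law in every rank, in degenerate cases, and with control of its poles. As with the period functions of Lewis and Zagier \cite{LZ}, it yields a difference equation at each cusp.

The second input is that a Laplace transform of the series has singularities only at points of $\mc L$, and has moderate growth there. For this we adapt the topological saddle point method of Malgrange and Pham \cite{Ma,Ph}; see \cite{FW} for related work on the state integrals of two knots. This excludes irregular solutions of the difference equation, and the Circle Method then gives Theorem \ref{thm:main}. For Theorem \ref{thm:gap} we restrict the transformation law to functions of subexponential growth and iterate it along continued fractions, in the manner of \cite{BD,HL}.

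Section \ref{sec:pre} contains a normal form and background material. Sections \ref{sec:trans} and \ref{sec:lap} provide the two inputs, and Section \ref{sec:cusp} combines them. The results above are proved in Section \ref{sec:proof} and illustrated in Section \ref{sec:ex}.

\section*{Notation}
\begin{itemize}
\item We write $e(x):=e^{2\pi ix}$, and $q=e(\tau)$, $\tilde q:=e(-1/\tau)$ for $\tau$ in the upper half-plane $\HH$.
\item We put $T:=-1/\tau$ and $w:=T/(2\pi i)$, so that $q=e^{-1/w}$ and $\tilde q=e^{-4\pi^2w}$.
\item For $\tau\in\C':=\C\setminus(-\infty,0]$ we put $b:=\sqrt\tau$, with $\re b>0$, and $\kappa:=(b+b^{-1})/2$.
\item The product $x\cdot y=\sum x_jy_j$ is bilinear, $e_j$ is the $j$-th unit vector, and $\CT$ is the constant term of a Laurent series on the torus $|y_i|=1$.
\item The constant $C$ may change from line to line.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

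\subsection{A normal form}
Let $\theta(y):=\sum_{n\in\Z}q^{n^2/2}y^n$. Given $m_0,\dots,m_r\in\Z^d$, $a_j\in\Q_{>0}$, and $b_j\in\Q$, we call
\begin{equation}\label{eq:nf}
\sum_{n\in\N_0^r}q^{\frac12|m_0+\sum n_jm_j|^2}\prod_{j=1}^r\frac{(e(b_j)q^{a_j})^{n_j}}{(q;q)_{n_j}}
=\CT\frac{y^{m_0}\,\theta(y_1)\cdots\theta(y_d)}{\prod_{j=1}^r(e(b_j)q^{a_j}y^{m_j};q)_\infty}
\end{equation}
a \emph{normal series}. The two sides agree by the first of Euler's identities
\begin{equation}\label{eq:euler}
\frac1{(x;q)_\infty}=\sum_{k\ge0}\frac{x^k}{(q;q)_k},\qquad (x;q)_\infty=\sum_{k\ge0}\frac{(-x)^kq^{k(k-1)/2}}{(q;q)_k}.
\end{equation}

\begin{lem}\label{lem:nf}
Every $q$-hypergeometric series is, for some $M\in\N$, a finite linear combination of series $q^cf(q^M)$ with $c\in\Q$ and $f$ normal.
\end{lem}

\begin{proof}
The lattice points of a Boolean combination of rational polyhedra form a finite disjoint union of sets $g_0+\N_0g_1+\dots+\N_0g_k$ with $g_1,\dots,g_k$ linearly independent \cite{ES}. So we may sum over such sets. Writing $n_i=\sum_{0\le m<n_i}1$, we may also assume that $\chi$ is periodic.

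Let $\langle\,,\rangle$ be the bilinear form of $Q$. Then $\langle x,x\rangle\ge0$ on the cone of summation. We claim that this cone is a finite union of rational cones, on each of which $\langle x,x'\rangle\ge0$ for all $x,x'$. If $\langle x,x\rangle>0$ for all $x\ne0$ in the cone, then any fine subdivision works. Otherwise there is a zero $g\neq0$. It lies in the kernel of the form restricted to the smallest face containing it, so it can be taken rational. As $g$ is a minimum, $\langle g,\cdot\rangle\ge0$ on the cone. The cone is the union of the joins of $g$ with its facets, and the claim follows by induction on the dimension.

We may therefore sum over $\N_0^k$, with $Q$ having nonnegative quadratic coefficients. After splitting off finitely many sums of lower rank, we may shift all $n_i$ by a large integer. This makes the linear coefficients positive. Take $M$ sufficiently divisible, restrict $n$ to residue classes, and split every Pochhammer symbol into symbols of base $q^M$. Rename $q^M$ as $q$, write $(x;q)_L=(x;q)_\infty/(xq^L;q)_\infty$, and apply \eqref{eq:euler}. Up to a constant and a fixed power of $q$, the summand now has the following factors: one factor $(\xi q^a)^{n_i}$ for each variable, with $a>0$ and $\xi$ a root of unity; at most one factor $1/(q;q)_{n_i}$ for each variable; and finitely many factors $q^{n_i(n_i-1)/2}$ and $q^{n_in_j}$.

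Let $\eta\in\Q_{>0}$ be small. The identities of Jacobi and Kronecker read, for $|y|=|y'|=1$,
\begin{align*}
\sum_{n\in\Z}q^{n(n-1)/2+\eta n}y^n&=(q,-q^\eta y,-q^{1-\eta}/y;q)_\infty,\\
\Bigg(\sum_{m,n\ge0}-\sum_{m,n<0}\Bigg)q^{mn+\eta(m+n)}y^my'^n&=\frac{(q,q,q^{2\eta}yy',q^{1-2\eta}/(yy');q)_\infty}{(q^\eta y,q^{1-\eta}/y,q^\eta y',q^{1-\eta}/y';q)_\infty}.
\end{align*}
They express each quadratic factor as a Laurent coefficient. The sums over the $n_i$ can then be evaluated. We obtain the constant term of a product of factors $(x;q)_\infty^{\pm1}$, where $x=\xi q^ay^m$ and $a>0$. Multiply and divide by $\theta(y_i)$ for each variable, and use the product formula in the denominator. Finally, remove each factor $(x;q)_\infty$ from the numerator by means of a new variable:
\[
(x;q)_\infty=(1-x)\CT_y\frac{\theta(y)}{(-q^{1/2}xy;q)_\infty}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:minor}
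Let $f$ be $q$-hypergeometric and $|q|=e^{-y}$ with $y\to0^+$. Then $f(q)\ll e^{C/y}$. For every $\eta>0$ there are $K_0,\Theta_0$ such that $f(q)\ll e^{\eta/y}$ whenever $q/|q|$ has angular distance at least $\Theta_0y$ from all roots of unity of order at most $K_0$.
\end{lem}

\begin{proof}
We may take $f$ normal. In \eqref{eq:nf} we have $\theta(y_i)\ll y^{-1/2}$. For $|x|=|q|^a$ we have
\[
|\log(x;q)_\infty|\le\sum_{m\ge1}\frac{|q|^{am}}{m|1-q^m|}.
\]
The $m$-th term is $O(1/(m^2y))$. Under the second hypothesis, the terms with $m\le K_0$ are $O(1/(\Theta_0y))$ for small $y$. Choose first $K_0$ and then $\Theta_0$.
\end{proof}

\subsection{The quantum dilogarithm}
Faddeev's function (see \cite{AK})
\[
\Psi(z):=\frac{(q\,e(bz);q)_\infty}{(e(z/b);\tilde q)_\infty}
\]
extends meromorphically to $(z,\tau)\in\C\times\C'$. Its polar divisor is $z=mb+n/b$ with $m,n\in\N_0$, and
\begin{equation}\label{eq:fad}
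\Psi(z-b^{\pm1})=\big(1-e(b^{\pm1}z)\big)\Psi(z),\qquad \Psi(z)\Psi(-z-2\kappa)=c(b)\,e\big(-\tfrac12(z+\kappa)^2\big),
\end{equation}
with $c(b)$ holomorphic and nonzero. For $-2\re\kappa<\re z<0$ we have
\[
\log\Psi(z)=\int\frac{e(zs)}{(1-e(-bs))(1-e(-s/b))}\frac{ds}s,
\]
integrated downward along a vertical line just to the right of $0$.

Fix $N>0$ and a compact set of $\tau$. For $M$ large, put $\Pi(X):=\prod_{0\le m,n\le M}(X-mb-n/b)$ and $\partial:=\frac1{2\pi i}\frac d{dz}$. Then $\Pi(z)\Psi(z)$ is holomorphic for $|\re z|<N$. As $\im z\to+\infty$ in this strip,
\begin{equation}\label{eq:fad2}
\Psi(z)^{\pm1}=O(1),\qquad \Pi(\partial)\Psi(z)^{\pm1}=O\big(e^{-2\pi N\im z}\big).
\end{equation}
To see this, move the line of integration to the right of $\re s=N$, exponentiate the residues, and use \eqref{eq:fad} to widen the strip.

\subsection{Difference equations}
Let $U(T)$ be an invertible matrix of functions meromorphic at $T=\infty$. The system $Y(T+1)=U(T)Y(T)$ has a formal fundamental matrix
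\begin{equation}\label{eq:formal}
\widehat G(w)\,w^J\diag\big(T^{\sigma_jT}e^{V_jw+P_j(w)}\big).
\end{equation}
Here $\widehat G$ is invertible over $\C((w^{-1/p}))$ for some $p\in\N$, the constant matrix $J$ commutes with the diagonal factor, $\sigma_j\in\Q$, and $P_j$ is a linear combination of the $w^{k/p}$ with $0<k<p$. The multiset of triples $(\sigma_j,V_j\bmod4\pi^2,P_j)$ is an invariant, and the triples of a subsystem are among those of the system. The $P_j$ are permuted by $w^{1/p}\mapsto e(1/p)w^{1/p}$. If all $\sigma_j$ and $P_j$ vanish, then one may take $p=1$. For these facts see \cite{PS}.

A \emph{lift} on a region is a holomorphic fundamental matrix of the form \eqref{eq:formal}, with $\widehat G$ replaced by a function $G$ asymptotic to it as $T\to\infty$ in the region. We quote two existence theorems.

\begin{prp}\label{prp:lift}
\textup{(1) (\cite{Im}, \cite[Chapter 11]{PS})} For $T_0\in\C$ and $k\in\Z$, there is a lift on the quadrant $k\pi/2<\arg(T-T_0)<(k+1)\pi/2$, for $|T|$ large.

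\textup{(2) (\cite{BF}, \cite[Chapter 9]{PS})} Suppose that all $\sigma_j=0$. For $\vartheta$ outside a countable set, $\widehat G$ is multisummable in the direction $\arg w=\vartheta$, with levels at most $1$. Its sum gives a lift on $|\arg w-\vartheta|\le\pi/2$, for $|w|$ large.
\end{prp}

Multisummation is linear over the field of convergent Laurent series.

\section{Transformation formulas}\label{sec:trans}

The aim of this section is the following proposition.

\begin{prp}\label{prp:system}
Every normal series is a power of $q$ times an entry of a finite vector $\mathbf f(\tau)$ of $q$-hypergeometric series with the following properties. The entries are permuted by $\tau\mapsto\tau+1$, and
\[
\mathbf f(\tau)=\Omega^\pm(\tau)\,\mathbf f(-1/\tau)\qquad(\tau\in\HH),
\]
where the matrices $\Omega^\pm$ are meromorphic on $\pm\C'$ with poles only at rational points.
\end{prp}

\subsection{The setup}
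Let $A:=(m_i\cdot m_j)_{1\le i,j\le r}$, with columns $A_j$. The series
\[
F(\lambda,\tau):=\sum_{n\in\N_0^r}\frac{q^{n\cdot An/2}e(\lambda\cdot n)}{\prod_j(q;q)_{n_j}}
\]
converges for $\im\lambda\in\R_{>0}^r+A\R^r$. Up to a power of $q$, the series \eqref{eq:nf} is $F(\alpha_1\tau+\beta_1,\tau)$ for some $\alpha_1,\beta_1\in\Q^r$ with $\alpha_1\in\R_{>0}^r+A\R^r$. We have
\begin{equation}\label{eq:q}
F(\lambda)-F(\lambda+\tau e_j)=q^{A_{jj}/2}e(\lambda_j)F(\lambda+\tau A_j).
\end{equation}
With $\mu:=\lambda/b$, define the state integral
\[
Z(\lambda,\tau):=\int_{\re z=\eta}e\big(\tfrac12z\cdot Az+\mu\cdot z\big)\prod_{j=1}^r\Psi(z_j)\,dz.
\]
By \eqref{eq:fad} and \eqref{eq:fad2}, it converges absolutely if
\begin{equation}\label{eq:conv}
\eta_j<0,\qquad 0<(A\eta+\re\mu)_j<\eta_j+\re\kappa\qquad(1\le j\le r).
\end{equation}
These conditions are convex. So $Z$ is independent of $\eta$, and for each $\tau\in\C'$ it is defined on a nonempty tube.

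\begin{lem}\label{lem:Z}
The function $Z$ extends meromorphically to $\C^r\times\C'$. If $\re\mu$ is bounded and $\tau$ lies in a compact set, then $Z$ becomes holomorphic and $O(e^{C|\mu|})$ after multiplication by finitely many factors $\ell(\lambda)-c\tau-c'$. Here $c,c'\in\Q$, and $\ell$ belongs to a finite set of nonzero rational linear forms depending only on $A$. Moreover, $Z$ satisfies \eqref{eq:q} and
\begin{equation}\label{eq:qt}
Z(\lambda)-Z(\lambda+e_j)=\tilde q^{-A_{jj}/2}e(\lambda_j/\tau)Z(\lambda+A_j).
\end{equation}
\end{lem}

\begin{proof}
We work locally in $\tau$, and take $N$ large in terms of $A$ and the bound for $\re\mu$. All functions below depend holomorphically on $\tau$. Call a function \emph{small} if it is holomorphic on $|\re z|<N$ and $O((1+|z|)^Ce^{-2\pi N|\im z|})$, locally uniformly in $\re z$. Say that $h$ has \emph{type $0$} if $\Pi(z)h$ is small. Say that $h$ has \emph{type $\pm$} if it is holomorphic and polynomially bounded on the strip, satisfies the smallness bound as $\im z\to\mp\infty$, and $\Pi(\pm\partial)h$ is small. Each type is preserved by its own operator, namely $z$ or $\pm\partial$.

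Let $\rho$ be an error function which tends to $1$ as $\im z\to+\infty$ and to $0$ as $\im z\to-\infty$. By Hermite interpolation, we can subtract polynomial multiples of $e^{z^2}$ from $\rho$ and $1-\rho$ to get entire functions $\rho_+$ and $\rho_-$ divisible by $\Pi(z)$. Put $\rho_0:=1-\rho_+-\rho_-$. By \eqref{eq:fad} and \eqref{eq:fad2}, $\rho_0\Psi$ has type $0$, $\rho_+\Psi$ has type $+$, and $\rho_-\Psi$ is $e(-\frac12(z+\kappa)^2)$ times a function of type $-$. Thus $Z$ is a sum of integrals
\[
I(\mu)=\int_{\re z=\eta}e\big(\tfrac12z\cdot A'z+\mu'\cdot z\big)\prod_jh_j(z_j)\,dz,
\]
where $A'=A-\diag(\epsilon)$, $\mu'=\mu-\kappa\epsilon$, and $\epsilon\in\{0,1\}^r$ marks the factors of type $-$. They all converge under \eqref{eq:conv}. We allow some $h_j$ to be replaced by small functions, and use induction on the number of remaining indices. To a remaining index attach the linear form $l_j(z):=z_j$ for type $0$, and $l_j(z):=(A'z)_j$ for type $\pm$.

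The integral $I$ converges if all entries of $\eta$ and of $\eta':=A'\eta+\re\mu'$ lie in $(-N,N)$, with $\eta_j<0$ for type $0$ and $\pm\eta'_j>0$ for type $\pm$. If the $l_j$ are independent, then these inequalities can be solved for every $\mu$ in the given range. They are convex in $(\eta,\re\mu)$, so this continues $I$ holomorphically, with the required bound.

Otherwise fix a nontrivial rational relation $\sum c_jl_j=0$. It involves an index of type $\pm$. Let $\ell(\mu'):=\sum c_j\mu_j'$, summed over these indices, and let $D_j$ be the operator of the type of $h_j$. Integrating by parts shows that multiplication of $I$ by $\ell(\mu')$ has the same effect as applying $\sum c_j'D_j$ to $\prod h_j$, where $c'_j=\pm c_j$. Let $R(X):=\prod(X-\sum c_j'\omega_j)$, where each $\omega_j$ runs over the roots of $\Pi$. By the Cayley--Hamilton theorem, $R(\sum c_j'D_j)$ lies in the ideal generated by the $\Pi(D_j)$. Hence $R(\ell(\mu'))I$ is a sum of integrals with more small factors. This completes the induction.

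The equations \eqref{eq:q} and \eqref{eq:qt} follow from \eqref{eq:fad} and the substitutions $z\mapsto z+b^{\pm1}e_j$. The three integrals involved converge for a nonempty open set of $\mu$ if $\re b^{\pm1}<\re\kappa$, that is, if $|\tau|^{\pm1}<1$. By continuation, both equations hold everywhere.
\end{proof}

\subsection{The transformation law}

\begin{lem}\label{lem:law}
There are finitely many meromorphic functions $W_l$ on $\C^r\times\C'$, indexed by $l\in\Z^r$, such that, wherever the series converge,
\[
F(\lambda,\tau)=\sum_lW_l(\lambda,\tau)\,F\Big(\frac{\lambda+l}\tau,-\frac1\tau\Big).
\]
The poles of the $W_l$ lie on a locally finite family of hyperplanes $\ell(\lambda)=c\tau+c'$ as in Lemma \ref{lem:Z}.
\end{lem}

\begin{proof}
Fix $\tau\in\HH$. Put $\tilde x_j:=e(\lambda_j/\tau)$, and for $k\in\Z^r$ regard $c_0(k):=F((\lambda+k)/\tau,-1/\tau)$ as a power series in $\tilde x$. By \eqref{eq:q}, $c_0$ is killed by the commuting operators
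\[
(\mc D_jc)(k):=c(k)-c(k-e_j)-\tilde q^{A_{jj}/2}e\big((\lambda_j+k_j)/\tau\big)\,c(k-A_j).
\]
Equation \eqref{eq:qt} says that $k\mapsto Z(\lambda+k)$ is killed by their transposes.

Let $d=\sum\mc D_j\,e_j\wedge$ be the Koszul differential on functions $\Z^r\to\C[[\tilde x]]\otimes\bigwedge\C^r$. Let $\chi_i$ be the indicator function of $k_i\ge0$, and set $c_i:=d(\chi_ic_{i-1})$. Since $dc_{i-1}=0$, the coordinates $k_1,\dots,k_i$ are bounded on the support of $c_i$. So the top-degree form $c_r$ has finite support, and we may define
\[
B(\lambda):=\sum_kZ(\lambda+k)c_r(k)=\sum_{k,l}p_{k,l}(\tilde x)\,Z(\lambda+k)\,c_0(l).
\]
The sums are finite, and the $p_{k,l}$ are polynomials over $\Z[\tilde q^{\pm1/2}]$ depending only on $A$. At $\tilde x=0$, the function $c_r$ is $\pm1$ at the origin and zero elsewhere.

Translating $\chi_i$ changes $c_i$ by some $dh$, with $k_1,\dots,k_i$ bounded on the support of $h$. Then $c_{i+1}$ changes by $d(\chi_{i+1}dh)=-d([d,\chi_{i+1}]h)$, which has the same shape. In the end $c_r$ changes by the differential of a finitely supported form, and $B$ is unchanged. Replacing $\lambda$ by $\lambda+e_i$ amounts to such a translation. Therefore $B$ is $\Z^r$-periodic. It also satisfies \eqref{eq:q}, because $Z$ does and $\tilde x$ is invariant under $\tau\Z^r$.

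Choose $\rho\in\R_{>0}^r$ on which none of the forms $\ell$ vanishes. Let $\delta>0$ be small, let $R\to\infty$, and consider the points
\[
\mu=i(R\rho+t),\qquad t\in\R^r,\quad|t|\le\delta R.
\]
Within any fixed distance of these points, $Z$ is holomorphic and $O(e^{CR})$, while $e(\lambda_j)$ and $\tilde x_j$ are exponentially small in $R$. So $B$ has a Fourier expansion $\sum B_ne(n\cdot\lambda)$ there. By \eqref{eq:q}, $(1-q^{n_j})B_n$ is a nonzero multiple of $B_{n-e_j}$. This forces $B_n=0$ for $n\notin\N_0^r$, and then $B=B_0F$. In particular
\[
B_0=\lim_{R\to\infty}\int_{|t|\le\delta R}B\,e^{-\pi t\cdot t}\,dt.
\]

To compute the limit, we may truncate the $c_r(k)$ at a high degree in $\tilde x$. Consider one term $\tilde x^mZ(\lambda+k)$. Shift $t$ by a fixed imaginary vector so that \eqref{eq:conv} holds at $\lambda+k$, and extend the integration to the whole translate of $\R^r$. The error is $O(e^{CR-\pi\delta^2R^2})$. By Fubini's theorem, with $z':=z+m/b$, the result is
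\[
\int_{\re z=\eta}e\big(\tfrac12z\cdot Az+k\cdot z/b\big)\,e^{\pi z'\cdot z'-2\pi R\rho\cdot z'}\prod_j\Psi(z_j)\,dz.
\]
Move each contour slightly to the right of the pole at $0$. All contributions tend to zero, except for the residue at $z=0$ when $m=0$. Hence
\[
B_0=\pm\bigg(\frac{b\,(q;q)_\infty}{(\tilde q;\tilde q)_\infty}\bigg)^r=\pm e\Big(\frac r8-\frac r{24}\Big(\tau+\frac1\tau\Big)\Big),
\]
by the transformation law of Dedekind's eta function. We take $W_l:=B_0^{-1}\sum_kp_{k,l}(\tilde x)Z(\lambda+k)$. The identity extends to the common domain of convergence, which is convex in $\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:system}]
Take an even $N$ with $\alpha_1,\beta_1\in\frac1N\Z^r$, and let $R:=1+\max|l|_\infty$ in Lemma \ref{lem:law}. For $\alpha_0\in\Z^r$ with all entries larger than $R$, put
\[
\mc A:=\{\alpha\in\tfrac1N\Z^r:|\alpha-\alpha_0|_\infty\le R\}.
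\]
We represent each $\beta\in\frac1N\Z^r/\Z^r$ by a vector with $|\beta+\alpha_0|_\infty\le1$. At $\tau=1$, the lines $\lambda=\alpha\tau+\beta$ with $\alpha\in\mc A$ pass through a compact set that is independent of $\alpha_0$. This set meets only finitely many polar hyperplanes $\ell(\lambda)=c\tau+c'$. Choose $\alpha_0$ so that $\ell(\alpha)\ne c$ for all of these and all $\alpha\in\mc A$. Then none of the lines lies in a polar hyperplane.

The lines with $\alpha=\alpha_1$ may do so. Substitute $\lambda=\alpha_1\tau+\beta+\epsilon\rho$ with $\rho$ generic, and let $p$ bound the orders of the poles of the $W_l$ along $\epsilon=0$. Let $\mathbf f$ consist of the series
\[
F(\alpha_1\tau+\beta,\tau)\qquad\text{and}\qquad(\partial_\lambda^mF)(\alpha\tau+\beta,\tau)\quad(\alpha\in\mc A,\ |m|\le p),
\]
for all $\beta$. They are permuted by $\tau\mapsto\tau+1$, since $F(\lambda,\tau+1)=F(\lambda+\frac12(A_{jj})_j,\tau)$.

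We have $(\alpha\tau+\beta+l)/\tau=-(\beta+l)T+\alpha$, and $-(\beta+l)\in\mc A$. For $\alpha\in\mc A$ we differentiate Lemma \ref{lem:law} and restrict it to the line. For $\alpha_1$ we take the coefficient of $\epsilon^0$. This gives $\Omega^+$. Its poles occur where a line crosses a polar hyperplane, hence at rational $\tau$. The involution $h(\tau)\mapsto\overline{h(-\bar\tau)}$ permutes the entries of $\mathbf f$ up to sign, and produces $\Omega^-$ from $\Omega^+$.
\end{proof}

\section{Estimates for the Laplace transform}\label{sec:lap}

\begin{prp}\label{prp:lap}
Let $f$ be $q$-hypergeometric. There is a closed discrete set $\mc V\subset\mc L$ such that
\[
g(t):=\int_1^\infty f\big(e^{-1/w}\big)e^{-tw}\,dw\qquad(\re t\text{ large})
\]
continues analytically along every path avoiding $\mc V$. Each branch is $O(|t-V|^{-C})$, for some $C$, as $t$ tends to a point $V\in\mc V$ along a ray.
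\end{prp}

By Lemma \ref{lem:nf} and a rescaling of $w$, we may assume that $f$ is a power of $q$ times the series \eqref{eq:nf}. By adding a zero coordinate to the $m_j$, we may assume that $d+r$ is even. In this section $w\geq1$ is real.

\subsection{An integral representation}
Put $u_j:=m_j\cdot v-2\pi ib_j$. Termwise integration shows that \eqref{eq:nf} equals
\begin{equation}\label{eq:gauss}
\Big(\frac w{2\pi}\Big)^{d/2}\int_{i\R^d}\frac{e^{wv\cdot v/2-m_0\cdot v}}{\prod_j(e^{-u_j}q^{a_j};q)_\infty}\,|dv|.
\end{equation}
We factor the integrand into gamma functions, as in \cite{Zh}. Binet's formula states that
\[
\Gamma(a+X)=\sqrt{2\pi}X^{a+X-\frac12}e^{-X+\mu_a(X)},\qquad\mu_a(X):=\int_0^\infty e^{-X\xi}\beta_a(\xi)\,d\xi,
\]
where $\xi\beta_a(\xi)=\frac{e^{-a\xi}}{1-e^{-\xi}}-\frac1\xi+a-\frac12$. Let $\re u>0$ and $u^{(k)}:=u+2\pi ik$. By Poisson summation, the symmetric sum $\sum_k\mu_a(wu^{(k)})$ equals $\frac{\beta_a(0)}{2w}+\frac1w\sum_{m\ge1}e^{-mu}\beta_a(\frac mw)$. In other words,
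\[
-\log(e^{-u}q^a;q)_\infty=w\Li_2(e^{-u})+(a-\tfrac12)\log(1-e^{-u})-\frac{\beta_a(0)}{2w}+\sum_{k\in\Z}\mu_a\big(wu^{(k)}\big).
\]
For $K\in\N$, the function
\[
H(u):=\Li_2(e^{-u})-\sum_{|k|\le K}\big(u^{(k)}\log u^{(k)}-u^{(k)}\big)
\]
extends holomorphically to $|\im u|<2\pi(K+1)$. Using Euler's gamma integral for $|k|\le K$, we obtain
\begin{multline}\label{eq:gamma}
\frac1{(e^{-u}q^a;q)_\infty}=\exp\Bigg(wH(u)+(a-\tfrac12)H'(u)-\frac{\beta_a(0)}{2w}+\sum_{|k|>K}\mu_a\big(wu^{(k)}\big)\Bigg)\\
\times\prod_{|k|\le K}\sqrt{\frac w{2\pi}}\int_\R e^{w(u^{(k)}s-e^s)+as}\,ds.
\end{multline}
By continuity this also holds for $\re u=0$, $|\im u|\le2\pi K$.

Put $u_{jk}:=u_j+2\pi ik$ and $D:=d+r(2K+1)$. On $X_K:=\{(v,s)\in\C^D:|\im u_j|<2\pi K\text{ for all }j\}$, define
\begin{align*}
\Phi&:=\frac12v\cdot v+\sum_jH(u_j)+\sum_j\sum_{|k|\le K}(u_{jk}s_{jk}-e^{s_{jk}}),\\
\omega&:=\exp\Bigg(-m_0\cdot v+\sum_j(a_j-\tfrac12)H'(u_j)+\sum_{j,k}a_js_{jk}\Bigg)dv\,ds.
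\end{align*}

\begin{lem}\label{lem:rep}
Given $L>0$, there are $C_0,R_0,L_1$ such that the following holds for every $L_2\ge L_1$ and all sufficiently large $K$. For some constant $c$,
\[
f\big(e^{-1/w}\big)=c\,w^{D/2}\int_{\mc C}e^{w\Phi}\bigg(1+\int_0^{L_1}e^{-\xi w}E(v,\xi)\,d\xi\bigg)\omega+O\big(e^{-Lw}\big).
\]
The function $E$ is holomorphic and bounded for $|\im u_j|\le\pi K$, $|\xi|\le L_2$. The chain $\mc C$ is semialgebraic with closed support. On it $\re v=0$, $|v|\le R_0$, $|\im s_{jk}|\le\pi/2$, $\re\Phi\le C_0$, and $\re s_{jk}$ is bounded above. On $\partial\mc C$ we have $\re\Phi\le-L-1$.
\end{lem}

\begin{proof}
The reciprocal of the product in \eqref{eq:gauss} is $O(e^{Cw})$. So we may restrict to $|v|\le R_0$ and insert \eqref{eq:gamma}. Write $u_{jk}=iy$, and let $S$ be large. Let $s_{jk}$ run from $-\infty$ to $\re s=S$ at height $\frac\pi2\max(-1,\min(1,y))$, then straight to the point $S+1$, and stop there. The omitted tail is negligible. On this path
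\[
\re(iys-e^s)\le-\tfrac\pi2|y|\quad\text{if }|y|\ge1,\qquad \re(iys-e^s)\le0\quad\text{if }|y|<1.
\]
The second case occurs for at most one $k$ for each $j$. Since $\re(iy\log(iy))=-\frac\pi2|y|$, we get $\re\Phi\le-\frac12|v|^2+C_0$ with $C_0:=r(\frac{\pi^2}6+\frac\pi2)$. The bound on $\partial\mc C$ holds once $R_0$ and then $S$ are large.

Let $L_1:=L+C_0+1$ and $|k|>K$. In Binet's integral, follow the segment from $0$ to $L_1/u_{jk}$, and then a ray at an angle $\pi/4$ to it in the right half-plane. On $\mc C$ this gives
\[
\mu_a(wu_{jk})=\frac{\beta_a(0)}{wu_{jk}}+\int_0^{L_1}e^{-\xi w}\,\frac{\beta_a(\xi/u_{jk})-\beta_a(0)}{u_{jk}}\,d\xi+O\bigg(\frac{e^{-L_1w}}{|u_{jk}|^2}\bigg).
\]
Recall that $\beta_a$ is holomorphic for $|\xi|<2\pi$, and note that the symmetric sum $\sum_{|k|>K}u_{jk}^{-1}$ is bounded for $|\im u_j|\le\pi K$. So the logarithm of the remaining factors, including the power of $q$, is $\int_0^{L_1}e^{-\xi w}E_0(v,\xi)\,d\xi+O(e^{-L_1w})$, with $E_0$ holomorphic and bounded on the stated domain. Take $E:=\sum_{n\ge1}E_0^{*n}/n!$, with convolution in $\xi$.
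\end{proof}

\subsection{Gradient estimates}
The critical points of $\Phi$ may be degenerate, non-isolated, or at infinity. The next lemma covers all of these cases.

\begin{lem}\label{lem:grad}
There are $N\in\N$, a finite union $\mc V\subset\mc L$ of cosets of $\frac{\pi^2}N\Z$, and constants $C,\eta>0$, all independent of $K$, such that the following holds at every point of $X_K$.
\begin{enumerate}
\item We have $|\nabla\Phi|\ge\eta\min(1,\dist(\Phi,\mc V))$.
\item If $V\in\mc V$ and $0<\delta:=|\Phi-V|<\eta$, then there is a vector $\Xi=(\Xi_v,\Xi_s)\in\C^D$ with
\[
d\Phi(\Xi)=\Phi-V,\qquad|\Xi|\le C,\qquad|\im\Xi_v|\le C\delta^\eta,\qquad|\im\Xi_s|\le\frac{CK^2}{\log(\delta)^2}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We first study a sequence of points, with varying $K$, along which $\varrho:=|\nabla\Phi|\to0$. We pass to subsequences freely, and implied constants may depend on the sequence.

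\emph{Step 1: Removing variables.} We may assume that each $x_j:=e^{-u_j}$ converges in $\mathbb P^1(\C)$. Let $J_0,J_1,J_\infty$ be the sets of $j$ with limit $0,1,\infty$, and let $J_*$ consist of the other $j$. For $j\in J_1$ there is one index $k$ with $u_{jk}\to0$. We write $\hat u_j,\hat s_j$ for the corresponding $u_{jk},s_{jk}$. Then $e^{\hat s_j}\to0$, since $\partial\Phi/\partial s_{jk}=u_{jk}-e^{s_{jk}}$.

Over all other pairs $(j,k)$, the sum $\sum|u_{jk}|^{-2}$ is bounded. For these pairs we have $s_{jk}=\log u_{jk}+\sigma_{jk}$ for suitable branches, with $\sum|u_{jk}\sigma_{jk}|^2\ll\varrho^2$. In terms of $y:=(v,(\hat s_j)_{j\in J_1})$, we have locally
\[
\Phi=\Phi_0(y)-\sum u_{jk}(e^{\sigma_{jk}}-1-\sigma_{jk}).
\]
The last sum and its derivatives in $y$ are $O(\varrho^2)$. We lift vectors in the $y$-space by keeping the $\sigma_{jk}$ fixed, that is, by $ds_{jk}=du_j/u_{jk}$. This changes lengths by a bounded factor. In particular $\nabla\Phi_0=O(\varrho)$.

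\emph{Step 2: An analytic model.} The inversion formula and the monodromy of $\Li_2$ give
\[
\Phi_0=Q_0(y)+h+2\pi i\,n\cdot y+\pi^2n'.
\]
Here $n'$ and the entries of $n$ lie in $\frac1N\Z$, where $N$ depends only on the $b_j$, and
\begin{align*}
Q_0&:=\frac12v\cdot v-\frac12\sum_{J_\infty}(m_j\cdot v)^2+\sum_{J_1}(m_j\cdot v)\hat s_j,\\
h&:=\sum_{J_0\cup J_*}\Li_2(x_j)-\sum_{J_\infty}\Li_2(x_j^{-1})+\sum_{J_1}\big(\Li_2(x_j)-\hat u_j\log\hat u_j+\hat u_j-e^{\hat s_j}\big).
\end{align*}
The function $h$ is a fixed holomorphic function of the $x_j^{\pm1}$ and $e^{\hat s_j}$ near their finite limits. Translating $y$ by $2\pi i$ times an integral vector changes only $n$ and $n'$. So we may assume that $\im y$ is bounded. Now $\nabla Q_0+2\pi in=O(1)$. The imaginary part shows that $n$ is bounded, and we take it constant. Then $\nabla Q_0(y)$ is bounded.

Let $\mc E$ be the rational subspace of $\ker Q_0$ on which $m_j\cdot v=0$ for all $j\in J_1\cup J_*$. Write $y=y'+y''$, with $y''\in\mc E_\C$ and $y'$ in a rational complement. Then $y'$ is bounded, and we may assume that $y'\to y_0'$. The quantities $x_j$ $(j\in J_0)$, $x_j^{-1}$ $(j\in J_\infty)$, and $e^{\hat s_j}$ are constant multiples of exponentials $e^{\ell_l(y)}$ of integral linear forms. We have $\xi_l:=e^{\ell_l(y'')}\to0$. The $\ell_l$ have no common zero on $\mc E\setminus\{0\}$, because $\nabla_vQ_0=v$ at such a vector. Differentiating $\Phi_0$ along $\mc E$ and passing to the limit shows that $n\perp\mc E$. Therefore
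\[
\Phi_0-V=\mc G(y',\xi),\qquad V:=V_*+\pi^2n',
\]
where $V_*$ is a constant and $\mc G$ is a fixed holomorphic germ vanishing at $(y_0',0)$. Here $\xi$ ranges over the closure of the algebraic torus $\{(e^{\ell_l(y'')})_l\}$.

\emph{Step 3: Resolution.} Suppose that $\delta_0:=|\Phi_0-V|\ne0$. By Hironaka's theorem there is a proper map from a manifold onto a neighborhood of $(y_0',0)$, biholomorphic where $\mc G\prod\xi_l\ne0$, on which $\mc G$ and the $\xi_l$ are locally monomials times units. We may assume that the lifted points converge. Among the local coordinates dividing $\mc G$, let $z$ be the one of least absolute value. Then $|z|\ll\delta_0^{\eta_0}$ for some $\eta_0>0$.

We have $z\partial_z\mc G=(k_0+O(z))\mc G$ with $k_0\in\N$. Also $z\partial_zy'=O(z)$ and $z\partial_z\ell_l(y'')=k_l+O(z)$, where $k_l\in\N_0$, and $\xi_l=O(z)$ if $k_l>0$. Rescaling $z\partial_z$, we get a vector $\Xi_0$ in the $y$-space with
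\[
d\Phi_0(\Xi_0)=\Phi_0-V,\qquad\Xi_0=O(1),\qquad\im\Xi_0=O(\delta_0^{\eta_0}).
\]
Moreover, for each $j$, either $du_j(\Xi_0)=O(\delta_0^{\eta_0})$ or $|\re u_j|\gg|\log\delta_0|$. In the second case $\im(1/u_{jk})\ll K/\log(\delta_0)^2$. So the lift of $\Xi_0$ satisfies the three bounds in (2), with $\delta_0$ in place of $\delta$.

It follows that $\delta_0\ll\varrho$. Hence, also when $\delta_0=0$,
\begin{equation}\label{eq:loj}
\delta=|\Phi-V|\ll|\nabla\Phi|.
\end{equation}
Suppose that $\delta>0$. If $\varrho\ge\delta^{2/3}$, take $\Xi:=(\Phi-V)\overline{\nabla\Phi}/\varrho^2$, which has length at most $\delta^{1/3}$. If $\varrho<\delta^{2/3}$, then the errors $O(\varrho^2)$ of Step 1 are $O(\delta^{4/3})$, and we multiply the lift of $\Xi_0$ by a factor $1+O(\delta^{1/3})$. In both cases we get a vector as in (2), with constants uniform along the subsequence.

\emph{Step 4: Uniformity.} Let $\mc V$ be the union of the cosets $V_*+\frac{\pi^2}N\Z$ over all sequences. Suppose that there are infinitely many cosets $V_1,V_2,\dots$. By a diagonal argument, a subsequence converges in $\C/\frac{\pi^2}N\Z$, say to $V$. Choose points at which $|\nabla\Phi|$ and the distance from $\Phi$ to $V_i$ are both $o(|V_i-V|)$. These points contradict \eqref{eq:loj}. So there are finitely many cosets.

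If the lemma failed, we could choose a counterexample with $C=i$ and $\eta=1/i$ for each $i\in\N$. Along a subsequence, either $\varrho$ is bounded below or $\varrho\to0$. In the first case the gradient vector used above works, and in the second case Step 3 applies. Both give a contradiction.

\emph{Step 5: The values $V_*$.} The point $y_0'$ is critical for $V_*+\mc G(y',0)$, and remains so on the affine subspace $\{\hat u_j=0:j\in J_1\}$. This subspace is a translate of a rational subspace by $2\pi i$ times a rational vector. On it the function is
\[
Q_0(y')+2\pi i\,n\cdot y'+\sum_{J_*}\Li_2(x_j)+\frac{\pi^2}6|J_1|.
\]
Its critical point equations are rational linear relations between $2\pi i$, the entries of $y'$, and the $\log(1-x_j)$. In exponential coordinates they locally define an algebraic variety over $\overline\Q$. Algebraic points are dense in this variety, and the critical value is locally constant. Hence $V_*\in\mc L$.
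\end{proof}

\subsection{Proof of Proposition \ref{prp:lap}}
Fix a smooth path $\gamma$ which starts in $\re t>C_0+1$, has distance at least $\delta_0$ from $\mc V$, and ends at $V+\delta_0e^{i\varphi}$. Here $V\in\mc V$, and $\delta_0<\min(1,\eta/2)$ is small. We continue the path along $t_\delta:=V+\delta e^{i\varphi}$, $0<\delta\le\delta_0$. Choose $L$ so that the whole path lies in $\re t>-L$, and let $L_2$ exceed $L_1$ plus its diameter. We choose $K$ below.

Put
\[
G_0(t):=\int_{\mc C}\frac\omega{(t-\Phi)^{D/2+1}},\qquad G(t,\xi):=\int_{\mc C}\frac{E(v,\xi)\,\omega}{(t-\Phi)^{D/2+1}}.
\]
By Lemma \ref{lem:rep}, $g$ is the sum of a function holomorphic for $\re t>-L$ and a constant multiple of
\[
G_0(t)+\int_t^{t+L_1}G(t',t'-t)\,dt'.
\]
We can take the last integral backward along the path and then straight to $t+L_1$, which lies in $\re t'>C_0$. So it suffices to continue and bound $G_0$ and $G$, uniformly for $|\xi|\le L_2$.

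\emph{Moving the chain.} Let $\chi\colon\C\to[0,1]$ be smooth, equal to $1$ for $|x|\le\frac13$ and to $0$ for $|x|\ge\frac12$. While $t=\gamma(\sigma)$, we move $\mc C$ by the vector field
\[
\gamma'(\sigma)\,\chi\Big(\frac{\Phi-t}{\delta_0}\Big)\frac{\overline{\nabla\Phi}}{|\nabla\Phi|^2}.
\]
By Lemma \ref{lem:grad}~(1), this field is bounded independently of $K$. While $t=t_\delta$, we use the time $-\log\delta$ and the field $-\chi((\Phi-t)/\delta)\,\Xi$. Here $\Xi$ is a smooth field obtained from Lemma \ref{lem:grad}~(2) by a partition of unity, at the cost of doubling $C$.

Both flows fix $\partial\mc C$. They keep the chain in $|\Phi-t|\ge\delta_0/4$ and in $|\Phi-t|\ge\delta/4$, respectively. The integrals of $\delta^{\eta}\,d\delta/\delta$ and $\log(\delta)^{-2}\,d\delta/\delta$ converge at $0$. So $\im s$ stays bounded, and $\im v$ stays bounded \emph{independently of $K$}. We now choose $K$ so large that this bound implies $|\im u_j|<\pi K$. The flows then exist for all time. At time $\delta$, the chain lies in the closed set
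\[
Y_\delta:=\big\{|\im v|\le R,\ |\im s|\le R',\ |\re v|\le C|\log\delta|,\ \re s_{jk}\le C|\log\delta|,\ |\Phi-t_\delta|\ge\delta/4\big\}
\]
for suitable constants $R,R',C$. During the first stage it lies in similar sets.

\emph{Definable representatives.} Since the imaginary parts are bounded, $\Phi$ and the family $Y_\delta$ are definable in the o-minimal structure $\R_{\mathrm{an},\exp}$. We use three standard facts; see \cite{vdD,DM}. Definable sets can be triangulated. Definable families of pairs are piecewise definably trivial (Hardt's theorem). Finally, by the Cauchy--Crofton formula, the members of a definable family of $k$-dimensional sets have uniformly bounded $k$-volume in each unit cube.

Over a bounded time the flows are proper. So the moved chain defines a class in the Borel--Moore homology of $(Y_\delta,|\partial\mc C|)$, and likewise during the first stage. This homology is computed by definable chains. On $Y_\delta$ we have
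\begin{equation}\label{eq:om}
|\omega|\ll\delta^{-C}\prod_{j,k}e^{a_j\re s_{jk}},
\end{equation}
which decays exponentially in all unbounded directions. Our integrands are closed $D$-forms, and $|\partial\mc C|$ has dimension $D-1$. By Stokes' theorem, their integrals over a definable representative depend only on the class. For nearby times, the moved chains are properly homotopic inside one slightly larger set of the same kind. Hence these integrals give the analytic continuations of $G_0$ and $G$.

By Hardt's theorem, the family $(Y_\delta,|\partial\mc C|)$ is definably trivial over some interval $(0,\delta_1]$. The moved chains form a continuous proper family, so their class is constant in this trivialization. Transporting one definable representative, we obtain a definable family of representatives. These have uniformly bounded volume in each unit cube. Summing \eqref{eq:om} over the cubes gives $G_0(t_\delta),G(t_\delta,\xi)\ll\delta^{-C}$. \qed

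\section{Asymptotics at roots of unity}\label{sec:cusp}

Let $f$ be $q$-hypergeometric, viewed as a function of $\tau$. We apply Lemma \ref{lem:nf}, and join the vectors given by Proposition \ref{prp:system} into one vector $\mathbf f$. Then $f(\tau/M)$ is a combination of the entries of $\mathbf f$ with entire coefficients.

For $x\in\R$, let $\mc O_x$ and $\mc M_x$ be the germs of holomorphic and meromorphic functions on a full complex neighborhood of $x$. Let $\mc F_x$ be the $\mc M_x$-span of the entries of $\mathbf f$, regarded as functions on $\HH$ near $x$. By Proposition \ref{prp:system}, substitution identifies $\mc F_x$ with $\mc F_{x+1}$, and with $\mc F_{-1/x}$ if $x\ne0$.

The orbits of these two operations are dense in $\R$, so an invariant nonempty open set is all of $\R$. A linear relation at $x$ persists near $x$, so the set where $\dim\mc F_x$ is minimal is open. Hence \emph{$\dim\mc F_x$ is constant}. It follows that elements of $\mc F_x$ which are independent at $x$ remain independent at nearby points.

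Since $\frac\tau{1-\tau}=-\frac1{\tau-1}-1$, the space $\mc F_0$ is stable under $\tau\mapsto\frac\tau{1-\tau}$, that is, under $T\mapsto T+1$.

\begin{prp}\label{prp:cusp}
Let the column $\mathbf h$ be a basis of a subspace of $\mc F_0$ which is stable under $T\mapsto T+1$. There are $V_j\in\mc L$ such that, for all small $\vartheta\ne0$ outside a countable set,
\begin{equation}\label{eq:cusp}
\mathbf h=Y(w)\,\mathbf p(\tilde q),\qquad Y(w)=G(w)\,w^J\diag\big(e^{V_jw}\big),
\end{equation}
for $|\arg w-\vartheta|\le\pi/2$, $\re w>0$, and $|w|$ large. Here $G$ is the multisum of an invertible matrix over $\C((w^{-1}))$. Each entry of $\mathbf p$ is holomorphic for $0<|\tilde q|<1$, meromorphic at $0$, and not identically zero.
\end{prp}

\begin{proof}
We have $\mathbf h(T+1)=U(T)\mathbf h(T)$, with $U$ invertible and meromorphic at $\infty$. Let $Y$ be a lift on one of the two upper quadrants with vertex $T_0=-i$. Then $\mathbf p:=Y^{-1}\mathbf h$ has period $1$, so it is a holomorphic function of $0<|\tilde q|<1$. By Lemma \ref{lem:minor} we have $\mathbf h\ll e^{C|T|}$ in closed sectors of the upper half-plane. Also $Y^{-1}\ll e^{C|T|}$ in vertical strips. So $\mathbf p$ is meromorphic at $\tilde q=0$. If an entry $p_j$ vanished identically, then a row of $Y^{-1}$ would give a relation among the entries of $\mathbf h$ at real points $\tau$ arbitrarily close to $0$. This is impossible.

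On the diagonal of the quadrant, $|p_j|\le\exp(-\sigma_j\re T\log|T|+O(|T|))$. This forces $\sigma_j\le0$ in the right quadrant and $\sigma_j\ge0$ in the left one. So all $\sigma_j$ vanish, and we may instead take $Y$ from Proposition \ref{prp:lift}~(2). Its sector contains one real direction of $T$ in its interior, so $\mathbf p$ again has the stated properties.

It remains to show that $P_j=0$ and $V_j\in\mc L$. For this we may assume that the subspace is $\mc F_0$ and that $\mathbf h$ consists of entries of $\mathbf f$. Expanding $\mathbf p$ gives
\[
\mathbf h=\sum_Ve^{Vw}\phi_V(w),\qquad\phi_V:=G\,w^J\diag\big(e^{P_j}\big)\mathbf c_V.
\]
Here $V\in\bigcup_j(V_j+4\pi^2\Z)$, the real parts of the $V$ are bounded above, and the $\mathbf c_V$ are constant vectors. For each $j$ there is a $V\equiv V_j\pmod{4\pi^2}$ such that the $j$-th entry of $\mathbf c_V$ is nonzero.

Take $p\ge2$ in \eqref{eq:formal}. Then $\phi_V\ll\exp(C|w|^{1-1/p})$ in the sector. By rotating the path of integration, $g_V(t):=\int_{w_0}^\infty\phi_V(w)e^{-tw}dw$ extends to $|\arg t+\vartheta|<\pi$. Near $0$ it is $O(\exp(C|t|^{-p}))$ in closed subsectors. In any right half-plane, the Laplace transform of $\mathbf h$ differs from a finite sum $\sum_Vg_V(t-V)$ by a holomorphic function. We choose $\vartheta$ so that the cut from one point $V$ never meets another.

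Proposition \ref{prp:lap} now shows that $g_V$ grows at most like a power of $1/|t|$ along each ray to $0$. By the Phragm\'en--Lindel\"of principle in narrow sectors, such a bound holds uniformly for $|\arg t+\vartheta|\le7\pi/8$. We invert the Laplace transform along the boundary of this sector, going around $0$ on a circle of radius $1/|w|$. This gives $\phi_V\ll|w|^C$ for $|\arg w-\vartheta|\le\pi/4$. Hence $\re P_j\le C\log|w|$ there, for all $j$. The conjugates of $P_j$ occur among the $P_i$ and have sum zero. So $\re P_j=O(\log|w|)$ in a sector, and $P_j=0$.

Finally, suppose that $V\notin\mc L$. Then $g_V$ is holomorphic at $0$, by Proposition \ref{prp:lap}. The inversion formula makes $\phi_V$ exponentially small, so $\mathbf c_V=0$. Thus all $V_j$ lie in $\mc L$.
\end{proof}

\begin{cor}\label{cor:cusp}
Let $f$ be a $q$-hypergeometric series in integral powers of $q$, and let $\zeta$ be a root of unity. There is a constant $C$ such that, for every $\vartheta_1<\pi/2$,
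\[
f\big(\zeta e^{-1/w}\big)=\sum_Ve^{Vw}\phi_V(w)+O(1)\qquad(w\to\infty,\ |\arg w|\le\vartheta_1).
\]
The sum is over finitely many $V\in\mc L$ with $\re V\le C$ and $|\im V|\le C$. Each $\phi_V$ is holomorphic and has a nonzero power-log expansion, uniformly in the sector.
\end{cor}

\begin{proof}
The series $f(\zeta q)$ is $q$-hypergeometric, so we may take $\zeta=1$. Write $f(\tau/M)$ in terms of a basis of $\mc F_0$, and use \eqref{eq:cusp} with $|\vartheta|<\pi/2-\vartheta_1$. The numbers $\im V_j$ do not depend on $\vartheta$, and Lemma \ref{lem:minor} bounds $\re V$. The terms with $\re V$ sufficiently negative contribute $O(1)$. Each $\phi_V$ is a sum of multisums times factors $w^\alpha\log(w)^l$, with the pairs $(\alpha\bmod\Z,l)$ distinct. If its expansion vanishes, then $\phi_V=0$ and we omit it.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:gap}}\label{sec:proof}

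\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\eta:=\e^2/9$ and $y:=\sqrt{\eta/n}$, and apply Cauchy's formula on $|q|=e^{-y}$. Take $K_0,\Theta_0$ from Lemma \ref{lem:minor}. Let $C$ be a common constant in Corollary \ref{cor:cusp} for the roots of unity $\zeta$ of order at most $K_0$, and let $\Theta\ge\Theta_0$ be large in terms of $C$ and $\eta$. The major arcs are $q=\zeta e^{-z}$ with $\re z=y$ and $|\im z|\le\Theta y$. The minor arcs contribute $O(e^{2\sqrt{\eta n}})$.

On the major arcs we use Corollary \ref{cor:cusp} with $\vartheta_1=\arctan\Theta$, and put $z=\xi/\sqrt n$. Up to $O(e^{2\sqrt{\eta n}})$, the coefficient $a(n)$ is a finite sum of terms
\begin{equation}\label{eq:term}
\frac{\zeta^{-n}}{2\pi i\sqrt n}\int_{\xi_-}^{\xi_+}e^{\sqrt n(\xi+V/\xi)}\phi_V\Big(\frac{\sqrt n}\xi\Big)d\xi,\qquad\xi_\pm:=\sqrt\eta(1\pm i\Theta).
\end{equation}
A term with $V=0$ is negligible. For $V\ne0$, let $h(\xi):=\re(\xi+V/\xi)$. Our choice of $\Theta$ gives $h(\xi_\pm)\le2\sqrt\eta$. We deform the path into two radial segments and an arc of the circle $|\xi|=\sqrt{|V|}$. On a radial segment $h$ is convex or increasing in $|\xi|$, so it is largest at an endpoint. On the arc,
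\[
h(\xi)=2\re\big(\sqrt V\big)\cos\big(\arg\xi-\arg\sqrt V\big).
\]
So if $\re\sqrt V\le\sqrt\eta$, then \eqref{eq:term} is $O(e^{\e\sqrt n})$.

If $\re\sqrt V>\sqrt\eta$, then $|\tan\arg\sqrt V|\le C/(2\eta)<\Theta$. The nondegenerate saddle point $\sqrt V$ is then interior to the arc, and it is the only maximum of $h$ on the path. Laplace's method shows that \eqref{eq:term} equals $\zeta^{-n}e^{2\sqrt{Vn}}S(\sqrt n)$, where $S$ has a power-log expansion. A leading term $c\,w^\alpha\log(w)^l$ of $\phi_V$ gives the leading term
\[
\frac c{2^{l+1}\sqrt\pi}\,V^{\frac14-\frac\alpha2}\,n^{\frac\alpha2-\frac34}\log(n)^l
\]
of $S(\sqrt n)$. So this expansion is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We keep the notation of Section \ref{sec:cusp}.

\emph{Step 1: The subexponential functions.} Let $\mc I_x$ be the $\mc O_x$-span of the entries of $\mathbf f$. It is a free module of rank $\dim\mc F_x$. Let $\mc N_x\subseteq\mc I_x$ consist of those $h$ which, in some neighborhood of $x$, are $O(e^{\e/\im\tau})$ for every $\e>0$. By hypothesis, $f(\tau/M)\in\mc N_x$ for all $x$.

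The quotient $\mc I_x/\mc N_x$ is torsion-free. So a basis of $\mc N_x$ extends to a basis of $\mc I_x$, and the latter remains a basis at nearby points. Hence the set where the rank of $\mc N_x$ is maximal is open. It is also invariant, so the rank is constant. It follows that a basis of $\mc N_x$ is a basis of $\mc N_{x'}$ for all $x'$ near $x$.

Cover $\R/\Z$ by finitely many intervals with such bases $\mathbf h$. For a small $y_0\le\frac14$, define a function of period $1$ on $0<\im\tau\le y_0$ by $\nu(\tau):=1+|\mathbf h(\tau)|$. Different choices change $\nu$ by bounded factors, and $f(\tau/M)\ll\nu(\tau)$.

\emph{Step 2: One modular step.} We claim that there are $C$ and $N\in\N$ such that, for $|\re\tau|\le\frac12$, $\im\tau\le y_0$, and $T=-1/\tau$,
\begin{equation}\label{eq:step}
\nu(\tau)\le C|\tau|^{-C}\begin{cases}1&\text{if }\im T>y_0,\\ \dist\big(T,\frac1N\Z\big)^{-C}\nu(T)&\text{if }\im T\le y_0.\end{cases}
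\end{equation}
At an irrational $x$, the substitution $\tau\mapsto-1/\tau$ identifies $\mc N_x$ with $\mc N_{-1/x}$, because $\Omega^\pm$ has no irrational poles. At a rational $x\ne0$ it identifies their meromorphic spans. By compactness, \eqref{eq:step} holds when $|\tau|$ is bounded away from $0$.

Near $0$, apply Proposition \ref{prp:cusp} to a basis $\mathbf h$ of $\mc N_0$. Let $e^{Vw}$ be the leading exponential of $e^{V_jw}p_j(\tilde q)$, which exists because $p_j\ne0$. In closed sectors of $\re w>0$ we have $|\mathbf h|\le e^{o(|w|)}$. Taking $\vartheta>0$, we get $\re(Vw)\le0$ for $0\le\arg w<\pi/2$. So $\re V\le0$ and $\im V_j\ge0$. Taking $\vartheta<0$ gives $\re V\le0$ and $\im V_j\le0$ in the same way. Thus all $V_j$ are real, and for either sign of $\vartheta$ all exponents occurring in \eqref{eq:cusp} are nonpositive.

It follows that $\mathbf h\ll|T|^C$ for $\im T>y_0$ and $|T|$ large. It also follows that $Y\ll|T|^C$ for $0<\im T\le y_0$, where the sign of $\vartheta$ is chosen according to that of $\re T$. In this range, writing $\mathbf h$ and $Y$ as functions of $T$, we have
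\[
\mathbf h(T)=Y(T)Y(T')^{-1}\mathbf h(T').
\]
Here $T'\in T+\Z$ is chosen with $T_1\le|\re T'|<T_1+1$ for a fixed large $T_1$, and with $\re T'$ of the same sign as $\re T$. The case already proved applies to $-1/T'$, and \eqref{eq:step} follows.

\emph{Step 3: Iteration.} Let $|\re\tau_0|\le\frac12$ and $y:=\im\tau_0\le y_0$. Put $\tau_{i+1}:=-1/\tau_i-n_i$, with $n_i\in\Z$ such that $|\re\tau_{i+1}|\le\frac12$. Stop at the first $m$ with $\im\tau_m>y_0$. For $i<m$ we have $|\tau_i|<\frac34$ and $\im\tau_{i+1}=|\tau_i|^{-2}\im\tau_i$. Also $\im\tau_m\le1/\im\tau_{m-1}\le1/y$. Therefore
\begin{equation}\label{eq:prod}
\prod_{i<m}|\tau_i|\ge y,\qquad m\ll\log(1/y).
\end{equation}

We next show that, for $i<m$,
\begin{equation}\label{eq:dist}
\dist\big(\tau_i,\tfrac1N\Z\big)\gg\prod_{i\le j\le i+N,\ j<m}|\tau_j|.
\end{equation}
Let $x_i$ be a nearest point of $\frac1N\Z$. Put $x_{j+1}:=-1/x_j-n_j$ until $j=m$, or $x_j=0$, or $|\tau_j-x_j|\ge\frac14$. Before this happens we have $0<|x_j|<1$, so the denominators of the $x_j$ decrease strictly. Hence there are at most $N$ steps. At each of them $|\tau_j-x_j|\ge\frac1N|\tau_j||\tau_{j+1}-x_{j+1}|$. At the last index, either $|\tau_j-x_j|\ge y_0$, or $j<m$ and $|\tau_j-x_j|=|\tau_j|$. This proves \eqref{eq:dist}.

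Now multiply the inequalities \eqref{eq:step} for $\tau_0,\dots,\tau_{m-1}$. By \eqref{eq:dist} and \eqref{eq:prod},
\[
\nu(\tau_0)\le C^m\prod_{i<m}|\tau_i|^{-C}\ll y^{-C'}
\]
for some $C'$. So $f(q)\ll(1-|q|)^{-C'}$ as $|q|\to1$. Cauchy's formula on $|q|=1-1/n$ gives $a(n)\ll n^{C'}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Suppose that $a(n)$ is not polynomially bounded. Then $\limsup n^{-1/2}\log|a(n)|>0$, by Theorem \ref{thm:gap}. Apply Theorem \ref{thm:main} with $\e$ smaller than this limit. Then $c:=\max_j2\re\sqrt{V_j}>\e$, and collecting the largest terms gives \eqref{eq:lead}.

Fix a residue class modulo $N$. Comparison with an integral shows that the partial sums of $n^{-1+i\beta}e^{i\gamma\sqrt n}$ over this class are bounded, unless $\beta=\gamma=0$. By Weyl's criterion, the points $(e^{i\gamma_j\sqrt n}n^{i\beta_j})_j$ are equidistributed, with logarithmic weights, in a connected torus. On the class, the sum in \eqref{eq:lead} is a trigonometric polynomial on this torus, and it is real if $a(n)$ is real. It is nonzero for some class, because the triples are distinct. When it is nonzero, its zero set has measure zero. The two densities are then the measures of the sets on which it is positive and negative.
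\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
Count the partitions of $n$ into distinct parts with more odd than even parts, and subtract the number with more even than odd parts. By \cite{BMRS}, the result is asymptotic to $e^{\pi\sqrt{n/3}}/(8\sqrt6\,n)$. This is \eqref{eq:lead} with $\zeta=1$ and $V=\pi^2/12=-\Li_2(-1)$. In the bias modulo $3$ studied there, all three cube roots of unity occur in the leading term. Corollary \ref{cor:main} applies to every such comparison, however much cancellation takes place.
\end{example}

\begin{example}
For $v_2(q):=\sum_{n\ge1}q^{2n^2-n}/(-q;q^2)_n$, the leading terms found in \cite{KKSW} have $\zeta=-1$ and
\[
V=-\frac{\pi^2}{24}\pm\frac14\Big(\Li_2\big(e^{\pi i/3}\big)-\Li_2\big(e^{-\pi i/3}\big)\Big).
\]
So the $\gamma_j$ in \eqref{eq:lead} can be nonzero. The series $\sigma(q)$ and $\sum_{m,n\ge1}m^kq^{mn}$ belong to the polynomial case, and the latter shows that arbitrarily large degrees occur.
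\end{example}

\begin{example}
The restriction to roots of unity in \eqref{eq:def} cannot be dropped. The coefficients of $\sum_{m\ge0}2^mq^{m^2}$ are not polynomially bounded, but they vanish outside a set of density zero. So they satisfy neither alternative of Corollary \ref{cor:main}.
\end{example}

\end{document}
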